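\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Lu}{L^2_{\mathrm{u}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\sn}{sn}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Asymptotic stability of the KdV tidal bore in $H^{-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

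\begin{abstract}
We determine the long-time behavior of every solution of the Korteweg--de Vries equation whose initial data is an $H^{-1}(\R)$ perturbation of a step. An incoming tide resolves into the Gurevich--Pitaevskii dispersive shock wave and solitons. An outgoing tide resolves into a rarefaction wave and solitons. The convergence holds modulo local translations and is uniform over the whole line, including the transition regions.

We assume no smallness, no weighted decay, and no spectral conditions. For perturbations in $H^1(\R)$ the convergence holds in $L^\infty$.
\end{abstract}

\maketitle

\section{Introduction}

The Korteweg--de Vries (KdV) equation
\begin{equation}\label{kdv}
\frac{d}{dt}u=-u'''+6uu'
\end{equation}
models long waves in a shallow channel, with the elevation of the water proportional to $-u$. When the water behind a front is higher than the water ahead of it, dispersion keeps the front from breaking. It opens instead into an expanding train of waves, called an undular bore or dispersive shock wave. Gurevich and Pitaevskii~\cite{GP} predicted the form of this wave train by Whitham's averaging method, and their solution has become the basic example of dispersive hydrodynamics.

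The Cauchy problem behind this picture is well understood. Killip and Vi\c{s}an~\cite{KV} proved that KdV is globally well-posed in $H^{-1}(\R)$, and this fails in every larger space $H^s(\R)$~\cite{Mol}. Laurens~\cite{La1,La2} extended their result to the class $W+H^{-1}(\R)$, where $W=c_1\tanh x+c_2$ is a step. A step feeds energy into the system for all time, and the estimates of~\cite{La1} come from Gr\"onwall's inequality. They do not say whether the solutions remain bounded, or whether they ever form a bore.

In this paper we answer both questions for all of these solutions. When $c_1\neq0$, a scaling, a Galilean boost, and the reflection $(t,x)\mapsto(-t,-x)$ reduce the problem to
\[
W(x)=\tfrac12(\tanh x-1),
\]
which rises from $-1$ to $0$. The limit $t\to+\infty$ then describes an incoming tide, and $t\to-\infty$ describes the mirror image of an outgoing one.

The profiles that appear are the solitons and the cnoidal waves
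\[
Q_\kappa(y)=-2\kappa^2\sech^2(\kappa y),\qquad
\Lambda_\alpha(y)=1-\alpha^2-2\dn^2(y,\alpha),\quad 0\le\alpha\le1 .
\]
Note that $\Lambda_0\equiv-1$ and $\Lambda_1=Q_1$. In terms of the complete elliptic integrals $\mathrm K$ and $\mathrm E$ of modulus $\alpha$, the Gurevich--Pitaevskii speed is
\begin{equation}\label{speed}
c(\alpha)=2(1+\alpha^2)-\frac{4\alpha^2(1-\alpha^2)\mathrm K}{\mathrm E-(1-\alpha^2)\mathrm K}.
\end{equation}
It increases from $-6$ to $4$ on $(0,1)$. We write $\alpha(c)$ for the inverse function, extended by $0$ for $c\le-6$ and by $1$ for $c\ge4$.

The operator $-\partial_x^2+u(0)$ has essential spectrum $[-1,\infty)$. We denote its eigenvalues below $-1$ by $-\kappa_1^2<-\kappa_2^2<\cdots$. There may be none, finitely many, or infinitely many.

\begin{thm}[Incoming tide]\label{T:in}
Let $u$ be the solution of~\eqref{kdv} with real initial data $u(0)\in W+H^{-1}(\R)$. There are functions $x_j(t)$ with $x_j(t)/t\to4\kappa_j^2$ as $t\to+\infty$ such that the following hold for every bounded interval $I$.
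\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item For every function $\delta(t)\to0$,
\[
\lim_{t\to+\infty}\ \sup_{x\le(4+\delta(t))t}\ \inf_{y\in\R}\ \bigl\|u(t,x+\cdot)-\Lambda_{\alpha(x/t)}(\cdot-y)\bigr\|_{H^{-1}(I)}=0 .
\]
\item For every $\delta>0$,
\[
\lim_{t\to+\infty}\ \sup_{x\ge(4+\delta)t}\ \Bigl\|u(t,x+\cdot)-\sum_{4\kappa_j^2\ge4+\delta}Q_{\kappa_j}\bigl(x+\cdot-x_j(t)\bigr)\Bigr\|_{H^{-1}(I)}=0 .
\]
\end{enumerate}
\end{thm}

By a diagonal argument, $\delta$ may tend to zero slowly in (b), so the two statements cover the whole line. Thus $u$ tends to $-1$ for $x\le-6t$, is locally the predicted cnoidal wave at every point of $-6t\le x\le4t$, and carries exactly one soliton for each eigenvalue ahead of the bore.

For the other direction of time, let $V(c)=0$ for $c\le0$, $V(c)=-c/6$ for $0\le c\le6$, and $V(c)=-1$ for $c\ge6$.

\begin{thm}[Outgoing tide]\label{T:out}
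Let $u$ be as above and set $\nu_j=(\kappa_j^2-1)^{1/2}$. There are functions $x_j(t)$ with $x_j(t)/t\to4\kappa_j^2+2$ as $t\to-\infty$ such that for every bounded interval $I$,
\[
\lim_{J\to\infty}\ \limsup_{t\to-\infty}\ \sup_{x\in\R}\ \Bigl\|u(t,x+\cdot)-V(x/t)-\sum_{j\le J}Q_{\nu_j}\bigl(x+\cdot-x_j(t)\bigr)\Bigr\|_{H^{-1}(I)}=0 .
\]
\end{thm}

Both theorems rest on bounds that are uniform in space and time.

\begin{thm}[Uniform bounds]\label{T:bdd}
For $u$ as above, the set $\{u(t,x+\cdot):t,x\in\R\}$ is precompact in $H^{-1}_{\loc}(\R)$. If $u(0)\in W+H^1(\R)$, then $u$ is bounded on $\R^2$, and Theorems~\ref{T:in} and~\ref{T:out} hold with $L^\infty(I)$ in place of $H^{-1}(I)$.
\end{thm}

These statements leave the translation parameters free, as is customary for asymptotic stability in unweighted spaces. We do not obtain a formula for the phase of the bore, a rate of convergence, or a description of the radiation beyond its uniform local decay.

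We now discuss earlier work. Khruslov~\cite{Khr} found the train of solitons at the leading edge of the bore, and the region behind it was studied by Venakides~\cite{Ven} and Bikbaev~\cite{Bik}. The closest results to ours come from the Riemann--Hilbert method. Egorova, Gladka, Kotlyarov, and Teschl~\cite{EGKT} and Egorova, Piorkowski, and Teschl~\cite{EPT} treated the bore; Andreiev, Egorova, Lange, and Teschl~\cite{AELT} treated the rarefaction wave; and Girotti, Grava, Jenkins, and McLaughlin~\cite{GGJM} treated a related class of soliton gases. These works give explicit phases and error terms in the interior of each region. They require regular scattering data, which for a step means smooth perturbations that decay rapidly.

For perturbations in $L^2$ or $H^{-1}$, Jost solutions need not exist, and there can be infinitely many eigenvalues as well as embedded singular spectrum; see~\cite{KS2}. In such spaces, asymptotic stability has been proved for solitons by monotonicity arguments~\cite{MM,MV,BK}. The stability of oscillatory shocks has recently been studied in the presence of viscosity~\cite{CEKS}, where they are traveling waves. The inviscid bore is not a traveling wave, and its width and energy grow linearly in time. We know of no earlier proof of its stability in an unweighted Sobolev space of any order.

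Our method is to classify the limits of $u(t_n,x_n+\cdot)$ as $(t_n,x_n)\to\infty$ in a given direction. There are three steps.

The first is compactness. Although the polynomial energies are not conserved, the modulus of the reflection coefficient is. A sum rule in the style of Deift and Killip~\cite{DK} shows that it is square integrable at high energy. We convert this into local control of $u$ at every point of spacetime by an orthogonality argument in the Hardy space.

The second step computes the exponential growth rate of the Weyl solutions along the sequence. This rate solves an obstacle problem of Lax--Levermore type~\cite{LL}, whose solution is the $g$-function familiar from~\cite{EGKT}. We derive the obstacle problem from the spectral measure alone, by arguments borrowed from the theory of orthogonal polynomials. The growth rate confines the spectrum of every limit to at most two bands.

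The third step shows that every limit is reflectionless on these bands. For translations in $x$ alone, this is the theorem of Remling~\cite{Rem}, based on work of Breimesser and Pearson~\cite{BP}. Their proof uses the fact that the transfer matrix at a nonreal energy preserves a half-plane. This fails for the time evolution. We recover an approximate version of it from Cauchy's formula with a Gaussian weight.

The paper is organized as follows. Section~\ref{S:green} constructs spacetime transfer matrices for $H^{-1}$ solutions. Sections~\ref{S:equi}, \ref{S:growth}, and~\ref{S:refl} carry out the three steps. In Section~\ref{S:main} we identify the limits and prove the theorems.

\section{Diagonal Green's function and transfer matrices}\label{S:green}

We fix a solution $u$ as in Theorem~\ref{T:in}; constants may depend on it. Points of spacetime are written $B=(t,x)$, with $O=(0,0)$. We set $\norm{f}_{\Lu}=\sup_x\norm{f}_{L^2(x,x+1)}$ and fix $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. A Herglotz function is an analytic map of the upper half-plane $\C^+$ to itself. Values of such functions on $\R$ are boundary values from above.

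From~\cite[Th.~1.1, Th.~1.2, and Cor.~6.4]{La1} we need the following. We have $u-W\in C(\R;H^{-1})$, and on bounded time intervals $u$ is the limit in this space of solutions with $u_n-W\in C(\R;H^s)$ for all $s$. We call the latter smooth solutions.

Define $L(t)=-\partial_x^2+u(t)$ by its quadratic form on $H^1$. For smooth solutions the spectrum does not depend on $t$, and norm resolvent convergence gives the same for $u$. Set $z_0=\inf\spec L-1$. The function $(L-z_0)^{-1}\delta_y\in H^1$ is positive, and its logarithmic derivative $r$ on $\{x<y\}$ does not depend on $y$. It satisfies the Miura relation (cf.~\cite{KPST})
\begin{equation}\label{miura}
u=r'+r^2+z_0
\end{equation}
and depends continuously on $u$ as an element of $L^2_{\loc}$. Testing~\eqref{miura} against translates of $\chi^2$ shows that $\norm{r(t)}_{\Lu}\lesssim1+\norm{u(t)-W}_{H^{-1}}$.

The next definitions make sense for any real $r\in\Lu$. For $z\in\C\setminus[z_0,\infty)$ write $z=z_0+\zeta^2$ with $\zeta\in\C^+$. The equation $L\psi=z\psi$ is equivalent to the Dirac system
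\begin{equation}\label{dirac}
\psi'=r\psi+\zeta\tilde\psi,\qquad \tilde\psi'=-r\tilde\psi-\zeta\psi .
\end{equation}
Up to a factor, this has a unique solution $(\psi_\pm,\tilde\psi_\pm)$ that is square integrable at $\pm\infty$. We define
\[
m_\pm=\frac{\psi_\pm'-r\psi_\pm}{\psi_\pm},\qquad
g=\frac1{m_--m_+},\qquad
n_\pm=\pm\frac{m_\pm}{\zeta},\qquad
b_\pm=\frac{i-n_\pm}{i+n_\pm}.
\]
Then $g$ is the diagonal Green's function of $L$. Differentiating $\Im(\bar\psi\psi')$ and $\Im(\bar\psi\tilde\psi)$ shows that $\pm m_\pm$ and $g$ are Herglotz in $z$, and that $n_\pm$ are Herglotz in $\zeta$. In particular $|b_\pm|<1$. If $r_n\to r$ in $L^2_{\loc}$ with bounded $\Lu$ norms, all these functions converge locally uniformly in $(x,z)$.

From~\eqref{dirac} we obtain $b_\pm'=r(1-b_\pm^2)\mp2i\zeta b_\pm$ and
\begin{equation}\label{gprime}
g'=(m_++m_-+2r)g .
\end{equation}
For $\zeta=i\mu$ with $\mu>0$, the first of these integrates to
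\begin{equation}\label{bint}
b_\pm(x)=\mp\int_0^\infty e^{-2\mu y}\,[r(1-b_\pm^2)](x\pm y)\,dy .
\end{equation}
If $\norm r_{\Lu}\le A$, then $|b_\pm|\lesssim A\mu^{-1/2}$ for $\mu\ge1$. The Schwarz--Pick lemma then gives
\begin{equation}\label{poly}
|m_\pm|+|g|+|g|^{-1}\le C_A\,\varpi(z)^N,\qquad
\varpi(z):=\frac{1+|z|}{\min\{1,\dist(z,[z_0,\infty))\}} .
\end{equation}
Here and below $N$ is an absolute constant that may increase from line to line. We write $g_B$ and $m_\pm(B)$ for these functions at the point $B$, and $v_\pm(B)=(1,m_\pm(B))^T$.

\begin{lem}[Transfer matrices]\label{L:M}
For each $B$ there are an analytic function $\phi_B$ on $\C\setminus[z_0,\infty)$ and an entire function $M_B:\C\to SL_2(\C)$, real on $\R$, such that
\begin{equation}\label{transfer}
M_B\,v_\pm(O)=\sqrt{g_B/g_O}\;e^{\pm\phi_B}\,v_\pm(B).
\end{equation}
We have $\phi_O=0$ and
\begin{equation}\label{phi}
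\partial_x\phi=-\frac1{2g},\qquad
\frac{d}{dt}\int\chi(y)\phi(t,x+y)\,dy=-\int\chi(y)\frac{u+2z}{g}(t,x+y)\,dy .
\end{equation}
If $\norm{r(s)}_{\Lu}\le A$ for all $s$ between $0$ and $t$, then
\begin{equation}\label{Mbound}
\log\norm{M_B(z)}\le C_A(1+|B|)(1+|z|)^N\qquad\text{for all }z\in\C.
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $u$ is smooth. Then $\partial_t\frac1{2g}=\partial_x\frac{u+2z}{g}$. This is~\cite[Prop.~3.1]{KV}; the proof there is an integration by parts against the Green's function and applies to any solution with bounded derivatives. We may therefore define $\phi$ by $\phi_O=0$ and
\[
d\phi=-\frac1{2g}\,dx-\frac{u+2z}g\,dt .
\]
The functions $\sqrt g\,e^{\pm\phi}$ are multiples of $\psi_\pm$ and solve the Lax system
\[
L\psi=z\psi,\qquad\partial_t\psi=(2u+4z)\psi'-u'\psi .
\]
Written for the vector $(\psi,\psi'-r\psi)^T$, this system has trace-free coefficients that are real polynomials in $z$. We let $M_B$ be its fundamental matrix from $O$ to $B$. This gives~\eqref{transfer} and~\eqref{phi}.

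By~\eqref{gprime} and~\eqref{poly}, we have $\norm{1/g}_{H^1(x,x+1)}\le C_A\varpi^N$. Together with~\eqref{miura} and~\eqref{phi}, this yields $|\phi_B|\le C_A(1+|B|)\varpi^N$. By~\eqref{transfer} and~\eqref{poly}, the function $f=\log\norm{M_B}$ obeys the same bound. Now $f$ is nonnegative and subharmonic on $\C$, so
\[
f(z)^p\le C_p\int_{|w-z|<1}f(w)^p\,dA(w)\qquad\text{for every }p>0 ;
\]
see~\cite[\S9, Lem.~2]{FS}, whose proof uses only the sub-mean value inequality. Taking $p<1/N$ gives~\eqref{Mbound}.

For general $u$, take smooth approximations. At each time $1/g_n\to1/g$ in $H^1_{\loc}$, with bounds that are uniform on bounded time intervals. Hence $\phi$ converges by~\eqref{phi}, and $M_B$ converges off $[z_0,\infty)$ by~\eqref{transfer}. By~\eqref{Mbound} and Vitali's theorem, $M_B$ converges on all of $\C$. The identities pass to the limit, and they imply~\eqref{Mbound} as before.
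\end{proof}

We will also use the Weyl matrix $\mathcal W=\frac g2(v_+v_-^T+v_-v_+^T)$. For real vectors $e$, a direct computation gives
\begin{equation}\label{ImW}
e^T(\Im\mathcal W)e=|g|^2\bigl(\Im m_+\,|e\cdot v_-|^2-\Im m_-\,|e\cdot v_+|^2\bigr).
\end{equation}
Thus $\mathcal W_B$ is a matrix Herglotz function. Let $S_B$ be its spectral measure, and let $\sigma_B$ be the upper left entry, which is the spectral measure of $g_B$. By~\eqref{transfer} we have $\mathcal W_B=M_B\mathcal W_OM_B^T$, so Stieltjes inversion gives
\begin{equation}\label{S}
dS_B(\lambda)=M_B(\lambda)\,dS_O(\lambda)\,M_B(\lambda)^T .
\end{equation}

Potentials in $H^{-1}$ are relatively form compact. Hence $m_+(O)$ is meromorphic on $\C\setminus[0,\infty)$ and $m_-(O)$ is meromorphic on $\C\setminus[-1,\infty)$. Near any $\lambda<0$, one of $v_+(O)$ and $v_+(O)/m_+(O)$ is analytic, nonvanishing, and real on $\R$. We call it a \emph{local frame} $v$ for $v_+$. The matrix $\mathcal W_O$ differs from a scalar multiple of $vv^T$ by a function that is analytic and real on $\R$. So there is a locally finite measure $\rho$, independent of $B$, such that
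\begin{equation}\label{rankone}
dS_B=(M_Bv)(M_Bv)^T\,d\rho\qquad\text{near }\lambda .
\end{equation}
The same holds near any $\lambda<-1$ with a local frame for $v_-$.

\section{Equicontinuity}\label{S:equi}

For $w_1,w_2\in\C^+$, let $d$ denote their hyperbolic distance and set
\[
\varrho(w_1,w_2)=\Bigl|\frac{w_1-w_2}{w_1-\bar w_2}\Bigr|,\qquad
D(w_1,w_2)=-\log(1-\varrho^2)=\log\frac{|w_1-\bar w_2|^2}{4\Im w_1\Im w_2}.
\]
Both are invariant under $SL_2(\R)$, and $\varrho$ is a metric. Since $D=2\log\cosh(d/2)$ is comparable to $\min(d,d^2)$, it obeys the triangle inequality up to a constant factor.

Define $R(\lambda)=\varrho(m_+(\lambda),\ol{m_-(\lambda)})$ when both points lie in $\C^+$, and $R(\lambda)=1$ otherwise. For rapidly decaying potentials this is the modulus of the reflection coefficient. By~\eqref{transfer}, $m_\pm(B)$ is the image of $m_\pm(O)$ under the M\"obius map $M_B(\lambda)$. Hence \emph{$R$ does not depend on $B$.}

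\begin{lem}\label{L:sum}
We have $\Im m_+(O)>0$ a.e.\ on $(0,\infty)$ and $\Im m_-(O)<0$ a.e.\ on $(-1,\infty)$. Moreover,
\begin{equation}\label{szego}
\int_1^\infty\log\Bigl(\frac1{1-R(\lambda)^2}\Bigr)\frac{d\lambda}{\sqrt\lambda}<\infty .
\end{equation}
If $u(0)\in W+H^1$, then also $\int_1^\infty R(\lambda)\,d\lambda<\infty$.
\end{lem}

\begin{proof}
For $0\le f\in C_c(\R)$, the integral $\int fD(m_+,\ol{m_-})\,d\lambda$ is lower semicontinuous under pointwise convergence of the Weyl functions in $\C^+$. Indeed, $\int f\log|\Im m_\pm|$ is upper semicontinuous by~\cite[\S5]{KS1}, and $\int f\log|m_+-m_-|$ is continuous by the exponential representation of Herglotz functions.

Choose $h\in H^{-1}(\R)$ equal to $u(0)$ on $(-1,\infty)$. For $\varkappa$ large, contraction mapping yields $w\in L^2$ with $h=w'+2\varkappa w+w^2$. Take $w_n\in C_c^\infty(0,\infty)$ converging to $w$ in $L^2(0,\infty)$, and set $h_n=w_n'+2\varkappa w_n+w_n^2$. Let $a(\kappa)$ be the reciprocal of the transmission coefficient of $h_n$ at energy $-\kappa^2$, and let $-\eta_j^2$ be its eigenvalues.

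The positive solution $\exp(\varkappa x+\int_0^xw_n)$ shows that $\eta_j<\varkappa$ and $\log a(\varkappa)=\int w_n$. We also have the standard facts
\[
\log a(\kappa)=\frac1\pi\int_\R\frac{\kappa\log|a(ik)|}{k^2+\kappa^2}\,dk+\sum_j\log\frac{\kappa-\eta_j}{\kappa+\eta_j},\qquad
\lim_{\kappa\to\infty}\kappa\log a(\kappa)=\tfrac12\int h_n .
\]
Subtracting $\varkappa\log a(\varkappa)$ from this limit gives
\[
\tfrac12\int w_n^2=\frac1\pi\int_\R\frac{k^2\log|a(ik)|}{k^2+\varkappa^2}\,dk+\sum_j\Bigl(\varkappa\log\frac{\varkappa+\eta_j}{\varkappa-\eta_j}-2\eta_j\Bigr),
\]
and each term of the sum is positive.

Since $h_n$ vanishes for $x<0$, we have $\log|a(ik)|^2=D(\psi_+'(0)/\psi_+(0),ik)$ for $k>0$. The ratio $\psi_+'(0)/\psi_+(0)$ converges to $m_+(O)+C$ for a real constant $C$, because $r(0,\cdot)-w$ is continuous near $x=0$. By semicontinuity,
\[
\int_0^\infty\frac{k^2}{1+k^2}\,D\bigl(m_+(O,k^2)+C,\,ik\bigr)\,dk<\infty .
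\]
Applying the same argument to the reflection of $u(0)+1$ gives this bound for $\ol{m_-(O,k^2-1)}+C'$. This proves the first assertion. Since $D(i\sqrt\lambda-C,\,i\sqrt{\lambda+1}-C')=O(\lambda^{-1})$, it also proves~\eqref{szego}.

Now let $u(0)\in W+H^1$, and write $R_h$ for the function $R$ of a potential $h$. For $h\in C_c^\infty$, the trace formulas of Zakharov and Faddeev~\cite{ZF} for the momentum and the energy bound $\int k^4\log|a(ik)|\,dk$ in terms of $\norm h_{H^1}$. By semicontinuity and Cauchy--Schwarz, $R_h\in L^1(1,\infty)$ for every $h\in H^1$.

Let $h_+$ equal $u(0)$ on $[0,\infty)$ and $0$ on $(-\infty,-1]$. Let $h_-$ equal $u(0)$ on $(-\infty,0]$ and $-1$ on $[1,\infty)$. Interpolate linearly in between, and let $h_0$ equal $h_+$ for $x\le0$ and $h_-$ for $x\ge0$. The triangle inequality at $x=0$ gives $R\le R_{h_+}+R_{h_0}+R_{h_-}$. Since $h_+$ and $h_-+1$ lie in $H^1$, only $R_{h_0}$ remains.

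For the potential $h_0$, put $k(x)=\sqrt{\lambda-h_0(x)}$ and $s=(\psi_+'-ik\psi_+)/(\psi_+'+ik\psi_+)$. Then
\[
s'=-2iks-\tfrac{k'}{2k}(1-s^2),\qquad s(1)=0,\qquad|s(-1)|=R_{h_0}.
\]
Here $k'/k=O(\lambda^{-1})$ and $h_0'$ is piecewise constant. Duhamel's formula and one integration by parts give $R_{h_0}=O(\lambda^{-3/2})$.
\end{proof}

\begin{prop}\label{P:compact}
The set $\{r(t,x+\cdot):t,x\in\R\}$ is precompact in $L^2_{\loc}(\R)$. In particular, $\sup_t\norm{r(t)}_{\Lu}<\infty$.
\end{prop}

\begin{proof}
We regard $b_\pm=b_\pm(B)$ and $R$ as functions of $\zeta\in\R$. Call a family in $L^2(d\zeta)$ \emph{tight} if it is bounded and its norms on $\{|\zeta|>Z\}$ tend to zero uniformly as $Z\to\infty$. The Riesz projection $P_+$ onto the Hardy space $H^2(\C^+)$ preserves tightness, as one sees from the decay of its kernel.

Where $R<1$ we have
\begin{equation}\label{bR}
|b_+-\ol{b_-}|=R\,|1-b_+b_-|,\qquad(1-|b_+|^2)(1-|b_-|^2)=(1-R^2)|1-b_+b_-|^2 .
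\end{equation}
Hence $|b_+-\ol{b_-}|\le2R$ almost everywhere, and $R\in L^2(d\zeta)$ by~\eqref{szego}. The functions $b_\pm$ are bounded and analytic in $\C^+$, and they vanish at $i\infty$ by~\eqref{bint}. Therefore
\[
b_+=P_+(b_+-\ol{b_-}),\qquad b_-=P_+(b_--\ol{b_+}).
\]
So $b_\pm$ form a tight family as $B$ ranges over $\R^2$.

The analytic function $f=\log(1-b_+b_-)$ vanishes at $i\infty$ and satisfies $|\Im f|\le\frac\pi2|b_+|$. Thus $f=2iP_+\Im f$ is tight as well. Considering $|b_+b_-|\le\frac12$ and $|b_+b_-|>\frac12$ separately, we see that $|f|\lesssim|b_+b_-|+|f|^2$. By~\eqref{bR},
\[
D(n_+,i)=-\log(1-|b_+|^2)\le-\log(1-R^2)+2|f| .
\]
Together with~\eqref{szego}, this gives
\begin{equation}\label{tail}
\epsilon(Z):=\sup_B\int_{|\zeta|>Z}D(n_+(B),i)\,d\zeta\to0\qquad\text{as }Z\to\infty .
\end{equation}

Let $\mathcal M(\zeta)$ be the M\"obius map by which~\eqref{dirac} transports $\tilde\psi/\psi$ from $x$ to $x+1$. The nonlinear Plancherel identity for the Dirac system~\cite{FT,Den} states that
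\begin{equation}\label{planch}
\pi\norm r_{L^2(x,x+1)}^2=\int_\R D(\mathcal M(\zeta)i,i)\,d\zeta .
\end{equation}
Since $\mathcal M$ is an isometry that sends $n_+(t,x)$ to $n_+(t,x+1)$, the region $|\zeta|>Z$ contributes at most $C\epsilon(Z)$. For real $\zeta$, the terms of~\eqref{dirac} involving $\zeta$ generate rotations about $i$, and the others move $i$ with speed $2|r|$. Hence $D(\mathcal Mi,i)\le2\int_x^{x+1}|r|$, and so
\[
\pi\norm r_{L^2(x,x+1)}^2\le4Z\norm r_{L^2(x,x+1)}+C\epsilon(Z).
\]
This proves the uniform bound.

Finally, suppose that translates $r_n$ converge weakly to $r_\infty$ in $L^2(0,1)$. Their transfer matrices converge locally uniformly in $\zeta$ by the Arzel\`a--Ascoli theorem. By~\eqref{planch},
\[
\limsup_n\pi\norm{r_n}_{L^2(0,1)}^2\le\pi\norm{r_\infty}_{L^2(0,1)}^2+C\epsilon(Z)
\]
for every large $Z$. So the convergence is strong.
\end{proof}

From now on~\eqref{poly} and~\eqref{Mbound} hold with a constant $A$ that does not depend on $B$. We write $\kappa=\sqrt{-z}$ with $\Re\kappa>0$.

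\begin{cor}\label{C:unif}
The following hold uniformly in $B=(t,x)$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item As $\kappa\to+\infty$, we have $2\kappa g_B\to1$ and $\phi_B=4\kappa^3t-\kappa x+(1+|B|)\,o(\kappa)$.
\item $\tr S_B$ is bounded on compact sets, and $\int(1+\lambda^2)^{-1}d\sigma_B\gtrsim1$.
\item If $u(0)\in W+H^1$, then $\kappa(g_B^{-1}-2\kappa)\to u(t,x)$ as $\kappa\to+\infty$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\zeta=i\mu$, so that $\mu-\kappa\to0$. By~\eqref{bint} and Proposition~\ref{P:compact}, we have $\mu b_\pm^2\to0$ in $L^\infty$ and $2\mu b_\pm\to\mp r$ in $\Lu$, uniformly in $t$. Since $m_\pm=\mp\mu\frac{1-b_\pm}{1+b_\pm}$, it follows that $2\kappa g\to1$ uniformly and that
\[
w_\pm:=\mp(r+m_\pm)-\kappa\to0\qquad\text{in }\Lu .
\]

The Riccati equation for $r+m_\pm=\psi_\pm'/\psi_\pm$ reads $u=\mp w_\pm'+2\kappa w_\pm+w_\pm^2$. With $s=w_++w_-=g^{-1}-2\kappa$, we obtain
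\begin{equation}\label{uw}
2u-2\kappa s=(w_--w_+)'+w_-^2+w_+^2,\qquad s'=(w_+-w_-)/g .
\end{equation}
In particular $\norm s_{H^1(x,x+1)}=o(\kappa)$. Moreover,
\[
\frac{u+2z}g=-4\kappa^3+us+\kappa\bigl[(w_--w_+)'+w_-^2+w_+^2\bigr].
\]
Tested against a translate of $\chi$, the last two terms are $o(\kappa)$. Now (a) follows from~\eqref{phi}.

The upper bound in (b) follows from~\eqref{poly} at $z=i$. For the lower bound, (a) gives $g_B(-\kappa^2)-g_B(-4\kappa^2)\ge\frac1{8\kappa}$ for a fixed large $\kappa$, and this difference is at most $C_\kappa\int(1+\lambda^2)^{-1}d\sigma_B$.

For (c), the identity
\begin{equation}\label{argid}
2i(\Im m_-)\,g=1-\frac{\ol{m_-}-m_+}{m_--m_+}
\end{equation}
shows that $|\arg g_B-\frac\pi2|\le\arcsin R$ on $\R$. The exponential representation of $g_B$ (cf.~\cite{GS}), normalized by (a), is
\[
\log(2\kappa g_B)=\int_{z_0}^\infty\frac{\frac1\pi\arg g_B(\lambda)-\frac12\mathbf 1_{\lambda>0}}{\lambda+\kappa^2}\,d\lambda .
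\]
By Lemma~\ref{L:sum} the numerator is dominated by a fixed integrable function. Hence $\kappa^2\log(2\kappa g_B)$ converges uniformly in $B$ to a bounded limit, and so does $\kappa s$. By~\eqref{uw}, the distributional limit of $\kappa s$ is $u$.
\end{proof}

\section{Exponential growth of the Weyl solutions}\label{S:growth}

In this section and the next, $B_n$ is a sequence with
\begin{equation}\label{direction}
T_n:=|B_n|\to\infty,\qquad B_n/T_n\to(\tau,\xi),
\end{equation}
and $M_n=M_{B_n}$. We will show that $T_n^{-1}\Re\phi_{B_n}$ converges to the solution of the following obstacle problem. We seek a locally bounded function $\Gamma$ on $\C$, continuous off $\{-1,0\}$, such that:
\begin{enumerate}[label=(O\arabic*),leftmargin=*]
\item $\Gamma$ is harmonic off $[-1,\infty)$ and vanishes on $(0,\infty)$;
\item $\Gamma$ is subharmonic near $(-1,0)$, nonpositive on $(-1,0)$, and harmonic near each point of $(-1,0)$ where it is negative;
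\item $\Gamma(z)-\Re(4\tau\kappa^3-\xi\kappa)\to0$ as $z\to\infty$.
\end{enumerate}

The solution is explicit. For $\ell\in[-1,0]$ let
\[
\Phi_\ell(z)=-\bigl(\xi+(2\ell+4z)\tau\bigr)\sqrt{\ell-z}.
\]
For $\alpha\in(0,1)$ let
\[
\Psi_\alpha=12\tau\int_0^\kappa(s^2-\gamma)\sqrt{\frac{s^2-\alpha^2}{s^2-1}}\,ds,
\]
where the square root is the principal one, and $\gamma\in(0,\alpha^2)$ is chosen so that the integral over $(0,\alpha)$ vanishes. The directions $(\tau,\xi)\ne0$ fall into four cases:
\[
\begin{array}{lllll}
\text{(I)}&\xi\ge\max(4\tau,0):&\Gamma=\Re\Phi_\ell,&\ell=0,&\Sigma=[\ell,\infty);\\[2pt]
\text{(II)}&\xi\le-6|\tau|:&\Gamma=\Re\Phi_\ell,&\ell=-1,&\Sigma=[\ell,\infty);\\[2pt]
\text{(III)}&6\tau<\xi<0:&\Gamma=\Re\Phi_\ell,&\ell=-\xi/(6\tau),&\Sigma=[\ell,\infty);\\[2pt]
\text{(IV)}&-6\tau<\xi<4\tau:&\Gamma=\Re\Psi_\alpha,&\alpha=\alpha(\xi/\tau),&\Sigma=[-1,-\alpha^2]\cup[0,\infty).
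\end{array}
\]

\begin{lem}\label{L:obstacle}
The function $\Gamma$ just defined is the only solution of \textup{(O1)--(O3)}. It vanishes on $\Sigma$ and has the following properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item At all but finitely many $\lambda\in\Sigma$, it is smooth up to the real axis from above, with $\partial_\eta\Gamma(\lambda+i\eta)|_{\eta=0^+}\ne0$. This derivative is positive when $\lambda<0$.
\item It has at most one zero $\lambda_*$ in $\R\setminus\Sigma$. This is $\lambda_*=-\xi/(4\tau)$ in case \textup{(I)} with $\tau>0$, and $\lambda_*=\frac12-\xi/(4\tau)$ in case \textup{(II)} with $\tau<0$ and $\xi<6\tau$. In all other cases there is none.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma_1,\Gamma_2$ be two solutions. A point other than $-1$ and $0$ at which $\Gamma_1>\Gamma_2$ either lies off $[-1,\infty)$, or lies in $(-1,0)$ and has $\Gamma_2<0$. In both cases $\Gamma_1-\Gamma_2$ is subharmonic nearby. So $(\Gamma_1-\Gamma_2)_+$ is subharmonic off $\{-1,0\}$, bounded, and tends to zero at infinity. It therefore vanishes, and uniqueness follows by symmetry.

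Expanding at infinity shows that $\Re\Phi_\ell$ satisfies (O3). It vanishes on $[\ell,\infty)$, where its upward derivative is
\[
-\frac{\xi+(12\lambda-6\ell)\tau}{2\sqrt{\lambda-\ell}} .
\]
In cases (II) and (III) this is positive on $(\ell,0)$. In cases (I) and (III) we have $\Phi_\ell<0$ on $(-1,\ell)$. The remaining claims in these cases can be read off from the formula for $\Phi_\ell$.

Now let $\tau>0$ and $\alpha\in(0,1)$. The integrand of $\Psi_\alpha$ is real for imaginary $s$ and imaginary on the cut $(\alpha,1)$. By the choice of $\gamma$, the function $\Re\Psi_\alpha$ is single-valued and vanishes on $\Sigma$. It is negative for $0<\kappa<\alpha$ and positive for $\kappa>1$. On the upper side of the cut the integrand has negative imaginary part, so $\Re\Psi_\alpha$ increases as we leave the cut.

Expanding the integrand at infinity, we see that (O3) holds with
\[
\xi/\tau=12\gamma-6(1-\alpha^2).
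\]
There is no constant term, because $\Re\Psi_\alpha$ vanishes for imaginary $\kappa$. The substitution $s=\alpha\sin\theta$ gives
\[
\gamma=\frac{(2-\alpha^2)\mathrm E-2(1-\alpha^2)\mathrm K}{3\,[\mathrm E-(1-\alpha^2)\mathrm K]},
\]
so $\xi/\tau=c(\alpha)$ as in~\eqref{speed}. The function $c$ is continuous, with limits $-6$ and $4$ at the endpoints. It is injective by the uniqueness already proved. Hence it is an increasing bijection onto $(-6,4)$.
\end{proof}

\begin{prop}\label{P:growth}
We have $T_n^{-1}\Re\phi_{B_n}\to\Gamma$ locally uniformly on $\C\setminus\R$. Moreover, every real $\lambda\notin\Sigma\cup\{\lambda_*\}$ has a neighborhood whose $S_{B_n}$-measure tends to zero.
\end{prop}

\begin{proof}
We abbreviate $v_\pm=v_\pm(O)$ and set
\[
\Gamma_n^\pm=T_n^{-1}\log\frac{|M_nv_\pm|}{|v_\pm|}.
\]
Since $\det M_n=1$, the bound~\eqref{Mbound} gives
\[
|\Gamma_n^\pm|\le T_n^{-1}\log\norm{M_n}\lesssim(1+|z|)^N .
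\]
By~\eqref{poly} and~\eqref{transfer}, we have $\Gamma_n^\pm=\pm T_n^{-1}\Re\phi_{B_n}+o(1)$ locally uniformly off $[z_0,\infty)$. After passing to a subsequence, $\Gamma_n^\pm$ converges there to $\pm\Gamma_\infty$. This limit is harmonic, symmetric under conjugation, and polynomially bounded. We will verify (O1)--(O3) for $\Gamma_\infty$.

If $v$ is a local frame for $v_+$, then $\Gamma_n^+$ differs by $O(T_n^{-1})$ from the subharmonic function $T_n^{-1}\log|M_nv|$. So $\Gamma_\infty$ extends subharmonically to $\C\setminus[0,\infty)$. In the same way, $-\Gamma_\infty$ extends subharmonically to $\C\setminus[-1,\infty)$. Hence $\Gamma_\infty$ is harmonic off $[-1,\infty)$.

\emph{Step 1: The obstacle.} By~\eqref{ImW}, \eqref{S}, and Corollary~\ref{C:unif}(b), for every compact interval $I$ we have
\[
\int_I|g_O|^2\,|\Im m_-(O)|\,|M_nv_+|^2\,d\lambda\le\pi\tr S_{B_n}(I)\lesssim_I1 .
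\]
By Lemma~\ref{L:sum}, the weight is positive a.e.\ on $(-1,\infty)$. Thus $T_n^{-1}\log^+|M_nv_+|\to0$ locally in measure there. For a.e.\ $\lambda>0$ the real and imaginary parts of $v_+$ span $\R^2$. So $T_n^{-1}\log\norm{M_n}\to0$ locally in measure on $(0,\infty)$.

We bound the subharmonic functions $T_n^{-1}\log^+|M_nv|$ and $T_n^{-1}\log\norm{M_n}$ by their Poisson integrals on small half-discs. This yields
\[
\Gamma_\infty\le C|\Im z|\ \text{ locally near }(-1,0),\qquad|\Gamma_\infty|\le C|\Im z|\ \text{ locally near }(0,\infty).
\]
Hence (O1) holds, and $\Gamma_\infty\le0$ on $(-1,0)$ by the sub-mean value inequality.

\emph{Step 2: Harmonicity off the contact set.} Suppose $\lambda_0<0$ and $\Gamma_\infty(\lambda_0)<0$. By Hartogs' lemma~\cite[Th.~4.1.9]{Hor}, there are $\epsilon,c_0>0$ such that
\begin{equation}\label{small}
|M_nv|\le e^{-c_0T_n}\qquad\text{for }|z-\lambda_0|\le3\epsilon\text{ and }n\text{ large}.
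\end{equation}
Let $p_n$ be the first component of $M_nv$. Its zeros are the poles of $m_+(B_n)$, so they are real and simple. We claim that for large $n$ at most one of them lies within distance $\epsilon$ of $\lambda_0$.

Suppose $\lambda_1\ne\lambda_2$ are two such zeros. Since $\Im(-1/g)\ge\Im m_+$, we have $g_{B_n}(\lambda_j+i\eta)\to0$ as $\eta\downarrow0$. Taking the difference quotient of these two values gives
\[
\lim_{\eta\downarrow0}\int\frac{d\sigma_{B_n}(\lambda)}{(\lambda-\lambda_1-i\eta)(\lambda-\lambda_2-i\eta)}=0 .
\]
On $J=[\lambda_0-2\epsilon,\lambda_0+2\epsilon]$ we have $d\sigma_{B_n}=p_n^2\,d\rho$ by~\eqref{rankone}. By~\eqref{small} and Cauchy's estimates, $|p_n(\lambda)|\lesssim e^{-c_0T_n}|\lambda-\lambda_j|$ on $J$. So $J$ contributes $O(e^{-2c_0T_n})$. Outside $J$ the limiting integrand is at least a constant multiple of $(1+\lambda^2)^{-1}$. Since $\sigma_{B_n}(J)\to0$, this region contributes at least a positive constant, by Corollary~\ref{C:unif}(b). This contradiction proves the claim.

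Off the real axis, $T_n^{-1}\log|p_n|\to\Gamma_\infty$ by~\eqref{poly}. These functions are subharmonic and bounded above, so they also converge in $L^1_{\loc}$. Their Riesz measures tend to zero near $\lambda_0$, and hence $\Gamma_\infty$ is harmonic there.

It follows that $\Gamma_\infty$ vanishes on the part of $(-1,0)$ that lies in the support of its Riesz measure. By the continuity principle~\cite[Th.~3.1.3]{Ran}, it is continuous at every point of $(-1,0)$. This proves (O2).

\emph{Step 3: Behavior at infinity.} As a function of $\kappa$, the limit $\Gamma_\infty$ vanishes on the imaginary axis. By odd reflection it is harmonic on $|\kappa|>1$. It is polynomially bounded and symmetric under conjugation, so
\[
\Gamma_\infty=\sum_{j\text{ odd},\ j\le2N}a_j\Re\kappa^j,\qquad a_j\in\R .
\]
By Corollary~\ref{C:unif}(a), $\Gamma_\infty=4\tau\kappa^3-\xi\kappa+o(\kappa)$ on the positive real axis. This determines the coefficients with $j>0$ and proves (O3).

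By Lemma~\ref{L:obstacle} we conclude that $\Gamma_\infty=\Gamma$, so the full sequence converges. Finally, let $\lambda\notin\Sigma\cup\{\lambda_*\}$ be real. Then $\lambda<0$ and $\Gamma(\lambda)\ne0$. If $\Gamma(\lambda)<0$, the last assertion follows from~\eqref{small} and~\eqref{rankone}. If $\Gamma(\lambda)>0$, then $\lambda<-1$, and we argue in the same way with a local frame for $v_-$.
\end{proof}

\section{Reflectionless limits}\label{S:refl}

\begin{prop}\label{P:refl}
Suppose that~\eqref{direction} holds and that $g_{B_n}\to g_\infty$ in $\C^+$. Then $\arg g_\infty(\lambda)=\frac\pi2$ for a.e.\ $\lambda\in\Sigma$.
\end{prop}

\begin{proof}
It suffices to work near a point $\lambda_0>-1$ as in Lemma~\ref{L:obstacle}(a). Assume first that the upward derivative of $\Gamma$ is positive. Choose $\epsilon,c_0\in(0,\frac12)$ so that $\lambda_0-2\epsilon>-1$ and $\Gamma\ge c_0\Im z$ on the box
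\[
\mathcal B=\{|\Re z-\lambda_0|\le2\epsilon,\ 0<\Im z\le\epsilon\}.
\]

Fix $\beta\in\C^+$. Let $\theta_n=M_n(1,\beta)^T$ and let $\beta_n=\theta_{n,2}/\theta_{n,1}$ be the image of $\beta$ under $M_n$. Using $\det M_n=1$ and~\eqref{transfer}, we obtain three expressions for the same function:
\begin{equation}\label{F}
F_n:=\frac1{m_-(B_n)-\beta_n}
=\frac{\theta_{n,1}\,(M_nv_-(O))_1}{m_-(O)-\beta}
=g_{B_n}\Bigl[1+\frac{\beta-m_+(O)}{m_-(O)-\beta}\,e^{-2\phi_{B_n}}\Bigr].
\end{equation}
The second shows that $F_n$ is analytic in $\C^+$ with $|F_n|\lesssim_\beta\norm{M_n}^2$, because $\Im m_-(O)<0$. The third, with Proposition~\ref{P:growth}, shows that $F_n-g_{B_n}$ is exponentially small on compact subsets of $\mathcal B$.

The first expression controls the boundary values. For real $\lambda$, the map $M_n(\lambda)$ is an isometry of $\C^+$. So by~\eqref{argid}, with $\beta_n$ in place of $m_+$,
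\begin{equation}\label{argF}
\bigl|\arg F_n(\lambda)-\tfrac\pi2\bigr|\le\arcsin\varrho\bigl(\beta,\ol{m_-(O,\lambda)}\bigr)\qquad\text{for a.e.\ }\lambda>-1 .
\end{equation}
In particular, $\Im F_n\ge0$ on the base of $\mathcal B$.

We next show that $\Im F_n\ge-o(1)$ in a smaller box. Let $h_n(z)=g_{B_n}(z+ie^{-T_n})$, which is a Herglotz function. By~\eqref{poly} and~\eqref{Mbound}, there is $C_0$ with $|F_n-h_n|\le e^{C_0T_n}$ on $\mathcal B$. Put
\[
\Theta=(C_0+2)/\epsilon^2,\qquad\delta=\min(\epsilon,c_0/\Theta),
\]
so that $\Theta\delta^2\le c_0\delta\le\frac14$. On the top edge $\Im z=\delta$ we have
\[
|F_n-h_n|\le e^{-2c_0\delta T_n+o(T_n)}+Ce^{-T_n}.
\]

Let $z_1=\lambda_1+i\eta$ with $|\lambda_1-\lambda_0|\le\epsilon$ and $0<\eta\le\delta/2$. We integrate $F_n-h_n$ against the kernel
\[
\frac{e^{-\Theta T_n(z-\lambda_1)^2}}{2\pi i}\Bigl(\frac1{z-z_1}-\frac1{z-\bar z_1}\Bigr)
\]
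around the rectangle $|\Re z-\lambda_1|<\epsilon$, $0<\Im z<\delta$. On the vertical sides the Gaussian has modulus at most $e^{-(C_0+1)T_n}$, and on the top at most $e^{c_0\delta T_n}$. So these three sides contribute $o(1)$, uniformly in $z_1$.

On the base, the kernel is nonnegative and at most the Poisson kernel $P_{z_1}$. At the pole $z_1$, the Gaussian takes the real value $e^{\Theta T_n\eta^2}\ge1$. Taking imaginary parts and using $\Im F_n\ge0$ on the base, we obtain
\[
e^{\Theta T_n\eta^2}\Im(F_n-h_n)(z_1)\ge-\int_\R P_{z_1}\Im h_n\,d\lambda-o(1)\ge-\Im h_n(z_1)-o(1).
\]
Since $\Im h_n(z_1)\ge0$, this gives $\Im F_n(z_1)\ge-o(1)$.

Consequently there are $\eta_n\downarrow0$ such that $F_n+i\eta_n$ maps the smaller box into $\C^+$. The harmonic functions $\arg(F_n+i\eta_n)$ are bounded there and converge pointwise to $\arg g_\infty$. Hence their boundary values converge weak-$*$ in $L^\infty$ on the base. Adding $i\eta_n$ only moves the argument closer to $\frac\pi2$, so~\eqref{argF} yields
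\[
\bigl|\arg g_\infty(\lambda)-\tfrac\pi2\bigr|\le\arcsin\varrho\bigl(\beta,\ol{m_-(O,\lambda)}\bigr)\qquad\text{for a.e.\ }|\lambda-\lambda_0|<\epsilon .
\]
Now let $\beta$ run through a countable dense subset of $\C^+$. By Lemma~\ref{L:sum}, $\ol{m_-(O,\lambda)}\in\C^+$ for a.e.\ such $\lambda$, and so the infimum of the right side is zero.

If instead the upward derivative of $\Gamma$ is negative, then $\lambda_0>0$, and $\Im m_+(O)>0$ a.e.\ nearby. We repeat the argument with $\Im\beta<0$ and $F_n=(\beta_n-m_+(B_n))^{-1}$. This exchanges the two Weyl solutions and replaces $\phi$ by $-\phi$.
\end{proof}

\section{Long-time asymptotics}\label{S:main}

Let $B_n=(t_n,x_n)$ satisfy~\eqref{direction}. By Proposition~\ref{P:compact}, along a subsequence $r(t_n,x_n+\cdot)\to r_\infty$ in $L^2_{\loc}$. Then
\[
u(t_n,x_n+\cdot)\to u_\infty:=r_\infty'+r_\infty^2+z_0\qquad\text{in }H^{-1}_{\loc},
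\]
and the diagonal Green's functions converge locally uniformly. We call $u_\infty$ a \emph{local limit} in the direction $(\tau,\xi)$.

\begin{prop}\label{P:class}
In case \textup{(IV)}, every local limit is a translate of $\Lambda_{\alpha(\xi/\tau)}$. In cases \textup{(I)--(III)}, every local limit is either the constant $\ell$ or a translate of $\ell+Q_{\sqrt{\ell-\lambda_*}}$. The latter is possible only if $\lambda_*$ exists and belongs to $\spec L$.
\end{prop}

\begin{proof}
For each $y\in\R$ we apply Propositions~\ref{P:growth} and~\ref{P:refl} to the points $(t_n,x_n+y)$. They show that the Green's function $g(y,\cdot)$ of $u_\infty$ has argument $\frac\pi2$ a.e.\ on $\Sigma$, and that its spectral measure is supported in $(\Sigma\cup\{\lambda_*\})\cap\spec L$. Write this set as $[E_0,E_1]\cup[E_2,\infty)$ with $E_0\le E_1\le E_2$, taking all three equal if there is no gap.

The function $g(y,\cdot)$ is positive below $E_0$, and it is real and increasing on $(E_1,E_2)$. The exponential representation and Corollary~\ref{C:unif}(a) therefore give
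\[
g(y,z)=\frac{\nu(y)-z}{2\sqrt{P(z)}},\qquad P(z)=\prod_{j=0}^2(E_j-z),\qquad\nu(y)\in[E_1,E_2].
\]
By~\eqref{gprime}, we have $\nu\in H^1_{\loc}$ and $\psi_-'/\psi_-=(g'+1)/(2g)$. The Riccati equation for this ratio becomes
\[
4(u_\infty-z)(\nu-z)^2=2(\nu-z)\nu''-(\nu')^2+4P(z).
\]
The coefficient of $z^2$ gives $u_\infty=E_0+E_1+E_2-2\nu$. The coefficient of $z$ then shows that $\nu$ is smooth. Evaluating the identity and its $z$-derivative at $z=\nu(y)$ gives
\[
(\nu')^2=4P(\nu),\qquad\nu''=2P'(\nu).
\]

In case (IV) we have $(E_0,E_1,E_2)=(-1,-\alpha^2,0)$. Thus $\nu$ is a translate of $-\alpha^2\sn^2(y,\alpha)$, and $u_\infty$ is a translate of $\Lambda_\alpha$. In the other cases $E_0=E_1$ and $E_2=\ell$. Either $\nu\equiv E_1$, and then $u_\infty\equiv\ell$; or $E_1=\lambda_*$ and $\nu$ is the homoclinic orbit, which gives the soliton.
\end{proof}

It remains to count the solitons. By~\eqref{S}, each $-\kappa_j^2$ is a simple eigenvalue of $L(t)$ for all $t$. Let $f_j(t,\cdot)$ be the $L^2$-normalized eigenfunction, and let $x_j(t)$ be a point where $|f_j(t,\cdot)|$ attains its maximum.

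\begin{lem}\label{L:sol}
As $t\to+\infty$, we have $x_j(t)/t\to4\kappa_j^2$, and the only local limit along $(t,x_j(t))$ is $Q_{\kappa_j}$. As $t\to-\infty$, we have $x_j(t)/t\to4\kappa_j^2+2$, and the only local limit is $-1+Q_{\nu_j}$. If $|t_n|\to\infty$ and a local limit along $(t_n,x_n)$ has the eigenvalue $-\kappa_j^2$, then $x_n-x_j(t_n)$ is bounded along the corresponding subsequence.
\end{lem}

\begin{proof}
Let $u_\infty$ be a local limit along $(t_n,x_j(t_n))$. The functions $f_j(t_n,x_j(t_n)+\cdot)$, normalized to equal $1$ at the origin, are bounded by $1$. By continuous dependence for~\eqref{dirac}, a subsequence converges to a bounded solution of $-f''+u_\infty f=-\kappa_j^2f$ with its maximum at the origin.

Among the potentials in Proposition~\ref{P:class}, only a soliton with $\lambda_*=-\kappa_j^2$ admits a nonzero bounded solution at this energy. That solution is a hyperbolic secant, so the soliton is centered at the origin. The direction is then determined by Lemma~\ref{L:obstacle}(b). This proves the first two assertions.

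Near $-\kappa_j^2$, the measure $\sigma_{(t,x)}$ is a point mass of weight $f_j(t,x)^2$. If a local limit along $(t_n,x_n)$ has this eigenvalue, then $f_j(t_n,x_n+y)^2$ converges for each $y$ to the square of its normalized eigenfunction. By Fatou's lemma, more than half of the mass of $f_j(t_n,\cdot)^2$ lies within a bounded distance of $x_n$. The same is true of $x_j(t_n)$, and the total mass is $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:in}]
It suffices to consider sequences $(t_n,x_n)$ with $t_n\to+\infty$ that have a direction and a local limit $u_\infty$. Let $c=\lim x_n/t_n\in[-\infty,\infty]$.

In (a) we have $c\le4$. If $c<4$, then $u_\infty$ is a translate of $\Lambda_{\alpha(c)}$ by Proposition~\ref{P:class}, and $\Lambda_{\alpha(x_n/t_n)}\to\Lambda_{\alpha(c)}$ locally uniformly. If $c=4$, then $u_\infty$ is zero or a translate of $Q_1$. Both are locally uniform limits of translates of $\Lambda_{\alpha(x_n/t_n)}$, since $\alpha(x_n/t_n)\to1$.

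In (b) we have $c\ge4+\delta$. Suppose that $x_n-x_j(t_n)$ has a bounded subsequence for some $j$ in the sum. By Lemma~\ref{L:sol}, $u(t_n,x_n+\cdot)$ and the sum have the same limit along a further subsequence. Otherwise the sum tends to zero, and $u_\infty=0$ by Proposition~\ref{P:class} and Lemma~\ref{L:sol}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:out}]
Take a sequence with $t_n\to-\infty$ that has a direction and a local limit. Only cases (I)--(III) occur, and in each of them $V(x_n/t_n)\to\ell$. If $x_n-x_j(t_n)$ has a bounded subsequence for some $j\le J$, then the difference in the theorem tends to zero along a further subsequence, by Lemma~\ref{L:sol}. Otherwise the sum tends to zero, and $u_\infty-\ell$ is either zero or a translate of $Q_{\nu_j}$ with $j>J$. The limit superior in the theorem is therefore $O(\sup_{j>J}\nu_j^2)$. This tends to zero as $J\to\infty$, because the eigenvalues can accumulate only at $-1$.
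\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bdd}]
The first assertion follows from Proposition~\ref{P:compact} and~\eqref{miura}. Let $u(0)\in W+H^1$. By Corollary~\ref{C:unif}(c), $u$ is the uniform limit on $\R^2$ of the bounded functions $\kappa(g^{-1}-2\kappa)$, so it is bounded. For fixed $\kappa$, these functions converge locally uniformly along every sequence that has a local limit. Hence $u(t_n,x_n+\cdot)\to u_\infty$ locally uniformly, and the two preceding proofs apply with $L^\infty(I)$ in place of $H^{-1}(I)$.
\end{proof}

\end{document}
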